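\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\RRP}{\mathbb{R}_{\geq 0}}
\newcommand{\rev}{\mathsf{REV}}
\newcommand{\srev}{\mathsf{SREV}}
\newcommand{\brev}{\mathsf{BREV}}
\newcommand{\la}{\mathsf{LA}}
\newcommand{\vcg}{\mathsf{VCG}}
\newcommand{\bvcg}{\mathsf{BVCG}}
\newcommand{\samp}{\mathsf{SAMP}}

\title{Revenue Gaps of Simple Auctions for Many Additive Buyers:\\ From $8$ to $1+\pi^2/6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
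\maketitle

\begin{abstract}
We study a seller who offers $m$ items to $n$ additive buyers with independent values. The optimal Bayesian mechanism ($\rev$) can be very complicated. Its two standard simple alternatives are {\sf Separate Selling} ($\srev$) and {\sf VCG with Entry Fees} ($\bvcg$). Yao (2015) proved that the better of the two is a constant approximation, and Cai, Devanur and Weinberg (2016) brought the constant to $8$. It has recently fallen much further, but only for one buyer. We prove three bounds that hold for any number of buyers and items.
\begin{enumerate}
\item For arbitrary independent values, $\rev\leq\srev+\frac{\pi^2}{6}\cdot\bvcg$. This lowers the gap from $8$ to $1+\pi^2/6<2.645$.
\item For regular values, $\bvcg$ alone is a $3$-approximation, and one sample from each distribution suffices to reach this ratio.
\item Against dominant-strategy mechanisms, the first bound holds even when the buyers' values for the same item are correlated.
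\end{enumerate}
We do not determine the exact gap. With the known lower bound, it now lies in $[2.19,\,2.645]$.
\end{abstract}

\section{Introduction}

How much revenue does a seller of several items give up by using a simple auction? Even for one additive buyer with independent values, the optimal mechanism may need lotteries and an unbounded menu. With many buyers, it may also be truthful only in the Bayesian sense. Two simple formats avoid these difficulties.
\begin{itemize}
\item[{\bf (a)}] {\sf Separate Selling} ($\srev$) runs one optimal single-item auction per item.
\item[{\bf (b)}] {\sf VCG with Entry Fees} ($\bvcg$) runs one second-price auction per item, and charges each buyer a fee for taking part. For one buyer, this is grand bundling ($\brev$).
\end{itemize}
Both are deterministic and dominant-strategy truthful. Each can be far from optimal, but the better of the two is a constant approximation. This was proved by \citet{BILW20} for one buyer and by \citet{Y15} for many buyers.

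For one buyer, the constant is now known fairly well. It went from $6$ to $5.2$ \citep{MS21}, and in 2026 to $1+\pi^2/6$ \citep{H26} and $2.5$ \citep{GH26}. The last paper also gives a lower bound of $2.19$. For many buyers, Yao's analysis gives $69$, and \citet{CDW16} proved
\[
\rev\leq 6\cdot\srev+2\cdot\bvcg .
\]
To our knowledge, the resulting factor of $8$ has not been improved since. This leaves open whether competition makes simple auctions much worse, or whether the known passages from one buyer to many are just wasteful.

\subsection{Our Results}

We show that the guarantee for many buyers is close to the guarantee for one.

\medskip\noindent
{\bf REV vs.\ SREV and BVCG.}
For independent values we prove $\rev\leq\srev+\frac{\pi^2}{6}\bvcg$ (Theorem~\ref{thm:main}). This extends the one-buyer inequality of \citet{H26} to any number of buyers with no loss in either coefficient. It remains true if each item is sold by the lookahead auction of \citet{R01} instead of Myerson's auction. As a consequence, deterministic dominant-strategy auctions always earn more than $37.8\%$ of the optimal Bayesian revenue, where the factor $8$ gave $12.5\%$.

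\medskip\noindent
{\bf REV vs.\ BVCG.}
For regular values, which need not be identically distributed, separate selling can be dropped: $\rev\leq 3\cdot\bvcg$ (Theorem~\ref{thm:regular}). The mechanism behind this bound needs only one sample from each distribution. The best possible factor is at least $2$.

\medskip\noindent
{\bf Correlated Buyers.}
Suppose that the items are independent, but the values for each item are arbitrarily correlated across buyers. Then the first inequality holds for the optimal dominant-strategy revenue (Theorem~\ref{thm:corr}). \citet{Y15} obtained a constant approximation in this setting.

\medskip\noindent
{\bf Techniques.}
Our argument parallels the one by which \citet{JLTX19} found the gap of $\pi^2/6$ between anonymous reserves and anonymous prices for a single item. They first control the second-highest value through the highest one, by the inequality $D_2\geq D_1(1-\ln D_1)$ between the two CDFs. They then solve a mathematical program whose worst case makes the posted-price constraint tight at every price. We reduce the multi-item problem to a shifted copy of that program, one per buyer.

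Three steps of the reduction are new.
\begin{itemize}
\item[{\bf (a)}] Facing competitors, the part of a buyer's surplus that he does not keep is not monotone in his values. An uncrossing argument shows that this cannot help the seller (Lemma~\ref{lem:structure}).
\item[{\bf (b)}] The value that a Bayesian mechanism can allocate to losing buyers is at most the second-price revenue (Lemma~\ref{lem:losers}).
\item[{\bf (c)}] This second-price term costs nothing in the final bound. The item payments collected together with an entry fee shift the program by exactly that amount (Lemma~\ref{lem:program}).
\end{itemize}

\subsection{Further Related Work}

The comparison of separate selling and bundling with the optimum goes back to \citet{HN17} and \citet{LY13}. Constant approximations for richer valuations appear in \citet{CM16} and \citet{CZ17}.

\medskip\noindent
{\bf The One-Buyer Argument.}
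The closest work is \citet{H26}, and we borrow several things from it: the study of value minus utility, the truncation by a grand-bundle offer, the functional $J$ below, its two-sample counterpart, and the scalar inequality for regular distributions. When all competing bids are zero, Lemmas~\ref{lem:structure}, \ref{lem:reduction}, \ref{lem:program} and~\ref{lem:reduction-reg} are due to Huang. We give full proofs because we need the general case.

\medskip\noindent
{\bf From One Buyer to Many.}
The mechanism $\bvcg$ is from \citet{Y15}. Splitting a buyer's values at an independent copy of the competing bids is the device of \citet{CDW16}. They bound the resulting term for losing buyers by $\srev$; Lemma~\ref{lem:losers} sharpens this to the second-price revenue. Setting entry fees from a sample is due to \citet{GK16}, who obtained a constant approximation for regular values.

\section{Notation and Preliminaries}

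{\bf Notations.}
We write $[n]=\{1,\dots,n\}$, $x\vee y=\max\{x,y\}$, $x\wedge y=\min\{x,y\}$ and $(x)_+=x\vee0$. A primed random variable is an independent copy. We put $0\ln0=0$. For a random variable $Z\geq0$, let
\[
J(Z)=\int_0^\infty\psi\big(\Prob[Z>z]\big)\dd z,
\qquad\text{where}\qquad
\psi(q)=q+(1-q)\ln(1-q)=\sum_{k\geq2}\frac{q^k}{k(k-1)} .
\]
The function $\psi$ increases from $\psi(0)=0$ to $\psi(1)=1$. Hence $Z_1\leq Z_2$ implies $J(Z_1)\leq J(Z_2)$.

\subsection{Distribution Families}

Buyer $i\in[n]$ has value $v_{ij}\geq0$ for item $j\in[m]$. Valuations are additive and utilities are quasi-linear. Except in Section~\ref{sec:corr}, all $nm$ values are independent. They may have atoms and infinite means.

The quantile function of a value $X$ is $\nu(q)=\sup\{x:\Prob[X\geq x]\geq q\}$, for $q\in(0,1)$. The distribution is \emph{regular} if the revenue curve $q\cdot\nu(q)$ is concave. Regularity is used only in Section~\ref{sec:regular}.

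\subsection{Mechanisms}
\label{sec:mech}

The benchmark $\rev$ is the supremum of expected revenue over all mechanisms that are Bayesian incentive compatible and interim individually rational. Randomization is allowed.

A bid of buyer $k$ \emph{beats} a bid of another buyer $i$ if it is larger, or if the two are equal and $k<i$. Fix a buyer $i$ and the values $v_{-i}$ of the others. Let $\beta_j=\max_{k\neq i}v_{kj}$, or $0$ if $n=1$. Let $I_j$ be the set of bids with which $i$ beats everyone on item $j$, so $I_j$ is $[\beta_j,\infty)$ or $(\beta_j,\infty)$. We call $(\beta_j,I_j)_{j\in[m]}$ the \emph{offer} to buyer $i$.

Given an offer and the buyer's values $X=(X_1,\dots,X_m)$, define his surplus, his item payments and their mean by
\[
S=S(X)=\sum_j(X_j-\beta_j)_+,\qquad P=\sum_j\beta_j\one\{X_j\in I_j\},\qquad V=\E[P].
\]
Also define
\[
\lambda_j=\sup_{p\geq\beta_j}\;p\cdot\Prob[X_j\geq p,\ X_j\in I_j],
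\qquad
B=\sup_{e\geq0}\;\E\big[(e+P)\one\{S\geq e\}\big].
\]
These expectations are over $X$, with the offer fixed. When several buyers are in play we add the index $i$, and $V_i,\lambda_{ij},B_i$ become functions of $v_{-i}$.

\medskip\noindent
{\bf Second-Price Auctions ($\vcg$).}
Each item goes to its highest bidder at the second-highest bid. The revenue is $\vcg=\sum_i\E[V_i]$.

\medskip\noindent
{\bf Separate Selling ($\srev$ and $\la$).}
$\srev$ is the sum over items of the optimal single-item revenue \citep{M81}. The lookahead auction \citep{R01} offers an item to its highest bidder, at the best price that is at least the second-highest bid. Using it for every item earns $\la=\sum_{i,j}\E[\lambda_{ij}]\leq\srev$.

\medskip\noindent
{\bf VCG with Entry Fees ($\bvcg$).}
Buyer $i$ is quoted a fee $e$ that depends only on $v_{-i}$. If $S\geq e$, he pays $e+P$ and receives the items that he wins. Otherwise he pays and receives nothing. The best fees earn $\bvcg=\sum_i\E[B_i]$. Taking $e=0$ shows that $V\leq B$, so $\vcg\leq\bvcg$.

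\medskip
The suprema above are unchanged if $e$ and $p-\beta_j$ are restricted to rationals. So they are measurable, and actual mechanisms approach them. We assume that $\bvcg$ is finite, as otherwise there is nothing to prove.

The following structural lemma is proved in Appendix~\ref{app:structure}.

\begin{lemma}
\label{lem:structure}
Fix an offer, and let $X$ have independent coordinates. Let $w:\RRP^m\to\mathbb{R}$ be bounded and continuous, with $w\leq S$. Suppose that in each coordinate $j$, the function $w$ is non-increasing on $[0,\beta_j]$ and non-decreasing on $[\beta_j,\infty)$. Put
\[
\Delta_j(y,z)=\big(w(z\vee\beta_j,X_{-j})-w(y\vee\beta_j,X_{-j})\big)_+ .
\]
Then the following hold.
\begin{enumerate}
\item $\E[w(X)]\leq\sum_j\E[\Delta_j(0,X_j)]+J(S(X))$.
\item $\E[w(X)]\leq\sum_j\E[\Delta_j(X_j',X_j)]+\E[S(X)\wedge S(X')]$.
\end{enumerate}
\end{lemma}

\begin{remark}
For a monotone $w$, Part 1 rests on an inequality about a down-closed set of probability $F$: the expected number of coordinates that alone keep $X$ out of the set is at least $-F\ln F$. For the set $\{\max_jX_j\leq z\}$, this is the inequality $D_2\geq D_1(1-\ln D_1)$ of \citet{JLTX19}. What the lemma adds is that the decrease of $w$ below $\beta_j$ is never charged. That decrease can be of order $\beta_j$ even for a buyer who almost never wins item $j$, so it could not be paid for.
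\end{remark}

\section{Optimal Revenue vs.\ Separate Selling and Entry Fees}
\label{sec:main}

We will reduce the problem to the following program. It is posed for a single buyer and a fixed offer, with $B$ scaled to $1$.

\medskip\noindent
\fbox{\begin{minipage}{0.97\textwidth}
\vspace{-.1in}
\begin{align}
&\max_{V\geq0,\ S\geq0}&&V+J(S)\tag{P}\label{prog}\\
&\text{subject to:}&&(e+V)\cdot\Prob[S\geq e]\leq1,\qquad\forall e\geq0\tag{C}\label{cstr}
\end{align}
\end{minipage}}
\medskip

Its value is $\pi^2/6$, which leads to our main theorem.

\begin{theorem}
\label{thm:main}
For any number of additive buyers and items with independent values,
\[
\rev\;\leq\;\la+\frac{\pi^2}{6}\cdot\bvcg\;\leq\;\Big(1+\frac{\pi^2}{6}\Big)\cdot\max\{\srev,\bvcg\}.
\]
\end{theorem}

\noindent
{\bf Proof Overview.}
Section~\ref{sec:reduction} splits a buyer's payment into three parts: the value of the items that he receives without winning them, his lookahead revenue, and $J(S)$. Section~\ref{sec:optimization} solves Program~\eqref{prog}. This shows that $\frac{\pi^2}{6}B$ covers $J(S)$ with $V$ to spare. Section~\ref{sec:competition} shows that the spare amounts, summed over the buyers, cover the first part.

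\subsection{Upper-Bound Analysis I: Reduction}
\label{sec:reduction}

A \emph{one-buyer mechanism} maps each type $x$ to an allocation $a(x)\in[0,1]^m$ and a payment $t(x)$. It is incentive compatible and individually rational. The offer in the next lemma is arbitrary, and need not be related to the mechanism.

\begin{lemma}
\label{lem:reduction}
Let $X$ have independent coordinates. For every one-buyer mechanism $(a,t)$ and every offer,
\[
\E[t(X)]\leq\sum_j\E\big[a_j(X)X_j\one\{X_j\notin I_j\}\big]+\sum_j\lambda_j+J(S).
\]
\end{lemma}

\begin{proof}
For $x\in\RRP^m$, let $u(x)=\big(\sup_z\{a(z)\cdot x-t(z)\}\big)_+$, where $z$ ranges over the types. The function $u$ is finite and convex. In each coordinate it is non-decreasing and $1$-Lipschitz. At every type $x$ we have $u(x)=a(x)\cdot x-t(x)$, the vector $a(x)$ is a subgradient of $u$, and $t(x)\geq-u(0)$.

\medskip\noindent
{\em Step 1: truncation.}
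Add the option of buying all items at a price $M$, and let the buyer take it when it is strictly better. His new payment is at least $t(X)\wedge M$. He switches only if $\sum_jX_j>M$. So the first sum in the lemma grows by at most $\sum_j\beta_j\cdot\Prob[\sum_kX_k>M]$, which vanishes as $M\to\infty$. By monotone convergence, it suffices to prove the lemma for the modified mechanism. We may therefore assume $u(x)\geq\sum_jx_j-M$ for all $x$.

\medskip\noindent
{\em Step 2: decomposition.}
Let $w=S-u$. This function is continuous, and $-u(0)-\sum_j\beta_j\leq w\leq S\wedge M$. In coordinate $j$, the slope of $S$ is $0$ below $\beta_j$ and $1$ above it, while the slope of $u$ lies in $[0,1]$. So $w$ satisfies the assumptions of Lemma~\ref{lem:structure}.

Write $a_j=a_j(X)$. Substituting $u=S-w$ into $t=a\cdot X-u$ gives
\begin{equation}
\label{eq:identity}
t(X)=\sum_ja_jX_j\one\{X_j\notin I_j\}+\sum_j\big(a_j\beta_j-(1-a_j)(X_j-\beta_j)\big)\one\{X_j\in I_j\}+w(X).
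\end{equation}
Since $t$ is bounded below and $w$ is bounded, every term here is bounded. Moreover,
\[
\Delta_j(0,X_j)=\big(X_j-\beta_j-u(X)+u(\beta_j,X_{-j})\big)\one\{X_j\in I_j\}.
\]
Take expectations in \eqref{eq:identity} and apply Part 1 of Lemma~\ref{lem:structure}. We get
\[
\E[t(X)]\leq\sum_j\E\big[a_jX_j\one\{X_j\notin I_j\}\big]+\sum_j\E[T_j]+J(S),
\]
where $T_j=\big(a_jX_j-u(X)+u(\beta_j,X_{-j})\big)\one\{X_j\in I_j\}$.

\medskip\noindent
{\em Step 3: one item at a time.}
Fix $X_{-j}$, and let $\alpha$ be the right derivative of $u(\cdot,X_{-j})$. It is non-decreasing with values in $[0,1]$, and $a_j\leq\alpha(X_j)$. Hence, when $X_j\in I_j$,
\[
T_j\leq X_j\alpha(X_j)-\int_{\beta_j}^{X_j}\alpha(p)\dd p=\beta_j\alpha(\beta_j)+\int_{(\beta_j,X_j]}p\dd\alpha(p).
\]
Since $X_j$ is independent of $X_{-j}$,
\[
\E[T_j\mid X_{-j}]\leq\alpha(\beta_j)\cdot\beta_j\Prob[X_j\in I_j]+\int_{(\beta_j,\infty)}p\,\Prob[X_j\geq p]\dd\alpha(p)\leq\lambda_j .
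\]
The last step holds because each price $p\geq\beta_j$ earns at most $\lambda_j$, and the weights sum to at most $1$.
\end{proof}

\subsection{Upper-Bound Analysis II: Optimization}
\label{sec:optimization}

We use the inequality of \citet{H60}: if $f$ and $g$ are bounded non-decreasing functions of independent real random variables, then $\E[fg]\geq\E[f]\,\E[g]$. Both $P$ and $\one\{S\geq e\}$ are such functions of $X$. So for every $e\geq0$,
\begin{equation}
\label{eq:harris}
B\geq\E\big[(e+P)\one\{S\geq e\}\big]\geq(e+V)\cdot\Prob[S\geq e].
\end{equation}
After scaling, this is constraint~\eqref{cstr}.

\begin{lemma}
\label{lem:program}
If $X$ has independent coordinates, then $V+J(S)\leq\frac{\pi^2}{6}\cdot B$ for every offer.
\end{lemma}

\begin{proof}
If $B=0$, then $V=0$ and $S=0$ almost surely. Otherwise scale all values so that $B=1$. By \eqref{eq:harris}, we have $V\leq1$ and $\Prob[S>z]\leq\min\{1,\frac{1}{z+V}\}$. Substituting $x=z+V$,
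\[
V+J(S)\leq V+\int_V^\infty\psi\big(\min\{1,1/x\}\big)\dd x=1+\int_1^\infty\psi(1/x)\dd x
=1+\sum_{k\geq2}\frac{1}{k(k-1)^2}=\frac{\pi^2}{6}.\qedhere
\]
\end{proof}

Program~\eqref{prog} attains this value whenever $V\leq1$ and $S+V$ has the equal-revenue tail $\min\{1,1/x\}$. The shift $V$ thus has no effect on the value, which is why the second-price term will be free.

\subsection{Upper-Bound Analysis III: Competition}
\label{sec:competition}

It remains to bound the value allocated to losing buyers. If ``losing'' refers to the actual bids, the second-highest value is an obvious bound. A Bayesian mechanism, however, gives us only interim incentive constraints, so losing must be judged against an independent copy of the bids. Several buyers can then lose while holding the highest values. The bound nevertheless survives in expectation.

\begin{lemma}
\label{lem:losers}
Let $Y_1,\dots,Y_n\geq0$ be independent bids for one item. Let $Y_{(2)}$ be the second-highest bid, or $0$ if $n=1$. Let $L_i(y)$ be the probability that a bid $y$ of buyer $i$ is beaten by some $Y_k$ with $k\neq i$. Then
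\[
\E\Big[\max_i\,Y_i\cdot L_i(Y_i)\Big]\leq\E[Y_{(2)}].
\]
\end{lemma}

\begin{proof}
Let $Z$ be the largest $Y_i$ that is beaten by some $Y_k'$ with $k\neq i$, or $0$ if there is none. For each $i$ we have $Y_iL_i(Y_i)\leq\E[Z\mid Y]$. So it suffices to show, for every $z\geq0$, that
\begin{equation}
\label{eq:losers}
\Prob[Z\leq z]\geq\Prob[Y_{(2)}\leq z].
\end{equation}

Generate $Y$ and $Y'$ as follows. Draw two values for each buyer, and toss a fair coin to decide which one is primed. Condition on the $2n$ values, and call a value \emph{high} if it exceeds $z$. The two events in \eqref{eq:losers} can be restated.
\begin{itemize}
\item $Z\leq z$ if and only if no high unprimed value is beaten by a high primed value of another buyer.
\item $Y_{(2)}\leq z$ if and only if at most one unprimed value is high.
\end{itemize}
Only the coins of buyers with a high value matter, and we count the outcomes of these coins. Let $d$ be the number of buyers with two high values. Let $s$ be the number of buyers with exactly one, and call these $s$ high values \emph{singles}.

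\medskip\noindent
{\tt [When $d\geq2$]:} No outcome has $Y_{(2)}\leq z$.

\medskip\noindent
{\tt [When $d=0$]:} Exactly $s+1$ outcomes have $Y_{(2)}\leq z$. For each $r\in\{0,\dots,s\}$, leave the top $r$ singles unprimed and prime the others. This gives $s+1$ outcomes with $Z\leq z$.

\medskip\noindent
{\tt [When $d=1$]:} Let buyer $i$ hold the two high values $\ell\leq h$. Exactly two outcomes have $Y_{(2)}\leq z$: all singles must be primed, and the coin of $i$ is free. We exhibit two outcomes with $Z\leq z$.

Suppose first that every single which beats $\ell$ also beats $h$. Leave exactly these singles unprimed. Then $Z\leq z$ for both results of the coin of $i$.

Otherwise, set $Y_i=h$ and $Y_i'=\ell$. Leave unprimed either exactly the singles that beat $h$, or exactly the singles that beat $\ell$. These two outcomes are different, and both have $Z\leq z$.

\medskip
So \eqref{eq:losers} holds given the $2n$ values, and hence unconditionally.
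\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a Bayesian incentive compatible and interim individually rational mechanism. Let $x_{ij}(v)$ be its allocation probabilities. For each buyer $i$, the interim allocation $a_{ij}(v_i)=\E[x_{ij}(v)\mid v_i]$ and the interim payment $t_i(v_i)$ form a one-buyer mechanism.

Apply Lemma~\ref{lem:reduction} to it, with the offer given by an independent copy $v'_{-i}$. Then use Lemma~\ref{lem:program} and average over $v_{-i}'$. Writing $L_{ij}$ for the function $L_i$ of Lemma~\ref{lem:losers} on item $j$, we obtain
\[
\E[t_i]\leq\sum_j\E\big[a_{ij}(v_i)\,v_{ij}L_{ij}(v_{ij})\big]+\sum_j\E[\lambda_{ij}]+\frac{\pi^2}{6}\,\E[B_i]-\E[V_i].
\]
Each item is allocated at most once, so $\sum_ix_{ij}(v)\leq1$. By Lemma~\ref{lem:losers},
\begin{equation}
\label{eq:under}
\sum_{i,j}\E\big[a_{ij}(v_i)\,v_{ij}L_{ij}(v_{ij})\big]
=\sum_j\E\Big[\sum_ix_{ij}(v)\,v_{ij}L_{ij}(v_{ij})\Big]
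\leq\sum_j\E\Big[\max_i\,v_{ij}L_{ij}(v_{ij})\Big]\leq\vcg .
\end{equation}
Summing over the buyers, the revenue is at most $\vcg+\la+\frac{\pi^2}{6}\bvcg-\vcg$.
\end{proof}

\section{Optimal Revenue vs.\ Entry Fees Alone}
\label{sec:regular}

We now assume that every value is regular. Let $\samp$ be the revenue of the following entry-fee mechanism. For each buyer $i$, draw one sample $v_i'$ of his values. Charge him the surplus that this sample would get from his offer, namely $\sum_j(v_{ij}'-\beta_j)_+$. This mechanism is dominant-strategy truthful, and $\samp\leq\bvcg$.

\begin{theorem}
\label{thm:regular}
For any number of additive buyers and items with independent regular values,
\[
\rev\leq\vcg+2\cdot\samp\leq3\cdot\bvcg .
\]
In particular, charging the sampled fees with probability $2/3$, and no fees otherwise, earns at least $\rev/3$.
\end{theorem}

\noindent
{\bf Proof Overview.}
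We repeat the reduction with Part 2 of Lemma~\ref{lem:structure}. Regularity then lets us replace the lookahead term by the second-price term.

\subsection{Upper-Bound Analysis}

\begin{lemma}
\label{lem:reduction-reg}
Let $X$ have independent regular coordinates, and write $S'=S(X')$. For every one-buyer mechanism $(a,t)$ and every offer,
\[
\E[t(X)]\leq\sum_j\E\big[a_j(X)X_j\one\{X_j\notin I_j\}\big]+V+\E[S\wedge S'].
\]
\end{lemma}

\begin{proof}
Steps 1 and 2 in the proof of Lemma~\ref{lem:reduction} give the function $w$ and identity~\eqref{eq:identity}. We claim that
\begin{equation}
\label{eq:regular}
\E[\Delta_j(X_j',X_j)]\leq\E\big[(1-a_j)X_j\one\{X_j\in I_j\}\big].
\end{equation}
Given the claim, take expectations in \eqref{eq:identity} and apply Part 2 of Lemma~\ref{lem:structure}. On the event $X_j\in I_j$, the terms for item $j$ add up to
\[
a_j\beta_j-(1-a_j)(X_j-\beta_j)+(1-a_j)X_j=\beta_j .
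\]
Their total expectation is $V$, as required.

To prove \eqref{eq:regular}, let $\nu$ be the quantile function of $X_j$, and let $R(q)=q\nu(q)$. Since $R$ is concave and non-negative, $\nu$ is locally Lipschitz on $(0,1)$, and $R(q)+(1-q)R'(q)\geq0$ almost everywhere. The latter inequality reads
\[
q(1-q)\cdot(-\nu'(q))\leq\nu(q).
\]
Fix $X_{-j}$, and let $\alpha$ be the right derivative of $u(\cdot,X_{-j})$. The function $g(q)=w(\nu(q)\vee\beta_j,X_{-j})$ is non-increasing and locally Lipschitz. Almost everywhere,
\[
-g'(q)=-\nu'(q)\cdot\big(1-\alpha(\nu(q))\big)\one\{\nu(q)>\beta_j\}.
\]
Write $X_j=\nu(Q)$ and $X_j'=\nu(Q')$ with independent uniform $Q$ and $Q'$. As $\Prob[Q<q<Q']=q(1-q)$,
\[
\E[\Delta_j(X_j',X_j)\mid X_{-j}]=\int_0^1q(1-q)\cdot(-g'(q))\dd q
\leq\E\big[(1-\alpha(X_j))X_j\one\{X_j>\beta_j\}\bigm|X_{-j}\big].
\]
Since $a_j\leq\alpha(X_j)$, this proves \eqref{eq:regular}.
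\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Apply Lemma~\ref{lem:reduction-reg} to each interim mechanism, as in the proof of Theorem~\ref{thm:main}. Together with \eqref{eq:under}, this gives
\[
\rev\leq2\cdot\vcg+\sum_i\E[S_i\wedge S_i'].
\]
Now fix a buyer and his offer. By the second inequality in \eqref{eq:harris}, applied with $e=S'$, and by the symmetry between $S$ and $S'$, the sampled fee earns
\[
\E\big[(S'+P)\one\{S\geq S'\}\big]\geq\E\big[S'\one\{S\geq S'\}\big]+V\cdot\Prob[S\geq S']\geq\tfrac12\E[S\wedge S']+\tfrac12V .
\]
Hence $2\cdot\samp\geq\vcg+\sum_i\E[S_i\wedge S_i']$, and the theorem follows.
\end{proof}

\subsection{Lower-Bound Analysis}

The standard tight instance for the lookahead auction shows that the factor $3$ cannot be lowered below $2$.

\begin{example}
\label{ex:two}
There is one item and a constant $H>1$. Buyer $1$ has $\Prob[v_1\geq x]=1/x$ for $x\in[1,H]$, and no mass above $H$. Buyer $2$ has value $1$. Both distributions are regular.

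Buyer $1$ always wins, and no total charge earns more than $1$ from him. So $\bvcg=1$. Offering the price $H$ to buyer $1$, and then the price $1$ to buyer $2$, earns $2-1/H$.
\end{example}

\section{Dominant-Strategy Revenue with Correlated Buyers}
\label{sec:corr}

In this section only the $m$ vectors $(v_{1j},\dots,v_{nj})$ are independent. Each of them may have any joint distribution. Let $\rev_{\mathrm{D}}$ be the optimal revenue among randomized mechanisms that are dominant-strategy truthful and individually rational at every profile, both in expectation over their own coins. The quantities $V_i$, $\lambda_{ij}$ and $B_i$ are now computed from the conditional distribution of $v_i$ given $v_{-i}$.

\begin{theorem}
\label{thm:corr}
For independent items and correlated buyers, $\rev_{\mathrm{D}}\leq\la+\frac{\pi^2}{6}\cdot\bvcg$.
\end{theorem}

\begin{proof}
Condition on $v_{-i}$. Buyer $i$ then faces a one-buyer mechanism, and his values are still independent across items. So Lemmas~\ref{lem:reduction} and~\ref{lem:program} apply with his actual offer. Averaging over $v_{-i}$ and summing over $i$ bounds the revenue by
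\[
\sum_j\E\Big[\sum_ix_{ij}(v)\,v_{ij}\one\{v_{ij}\notin I_{ij}\}\Big]+\la+\frac{\pi^2}{6}\bvcg-\vcg .
\]
A buyer who loses item $j$ values it at no more than the second-highest bid, and $\sum_ix_{ij}(v)\leq1$. So the first sum is at most $\vcg$.
\end{proof}

\section{Conclusions}

Table~\ref{tab:summary} lists the current bounds. The lower bound of $2.19$ is the one-buyer construction of \citet{GH26}. It applies to every $n$, because buyers with zero values can be added.

\begin{table}[h]
\centering
{\small
\begin{tabular}{|l|l|c|l|}
\hline
Setting & Comparison & Ratio & Upper bound\\
\hline\hline
One buyer & $\rev$ vs.\ $\max\{\srev,\brev\}$ & $[2.19,\,2.5]$ & \citet{GH26}\\
\hline
One buyer, regular & $\rev$ vs.\ $\brev$ & $2$ & \citet{H26}\\
\hline\hline
Many buyers & $\rev$ vs.\ $\max\{\srev,\bvcg\}$ & $[2.19,\,\mathbf{2.645}]$ & Theorem~\ref{thm:main} (previously $8$)\\
\hline
Many buyers, regular & $\rev$ vs.\ $\bvcg$ & $[2,\,\mathbf{3}]$ & Theorem~\ref{thm:regular}\\
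\hline
Correlated buyers & $\rev_{\mathrm{D}}$ vs.\ $\max\{\srev,\bvcg\}$ & $[2.19,\,\mathbf{2.645}]$ & Theorem~\ref{thm:corr}\\
\hline
\end{tabular}}
\caption{Revenue gaps for additive buyers. New bounds are in bold.}
\label{tab:summary}
\end{table}

The worst-case gap for many buyers is therefore at most $1.21$ times the gap for one buyer. Its exact value remains open, as it does for one buyer, where the bound of $2.5$ is better than ours. We also do not know whether the two gaps are equal, or whether the factor in Theorem~\ref{thm:regular} can be lowered to $2$.

\appendix

\section{Proof of Lemma~\ref{lem:structure}}
\label{app:structure}

We first treat finite supports. Let $X_j$ take the values $x_{j,1}<x_{j,2}<\cdots$, each with positive probability, and let $\Omega$ be the product of the supports. Let $X^{(j)}$ denote $X$ with coordinate $j$ lowered to $x_{j,1}$.

\subsection{An Isoperimetric Inequality}

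The next fact is a standard consequence of the tensorization of entropy, which is how \citet{H26} proceeds. We include a direct proof.

\begin{fact}
\label{fact:iso}
Let $D\subseteq\Omega$ be down-closed, and let $F=\Prob[X\in D]$. Then
\[
\sum_j\Prob\big[X\notin D,\ X^{(j)}\in D\big]\geq-F\ln F .
\]
\end{fact}

\begin{proof}
We use induction on $m$. The cases $m=0$ and $F=0$ are trivial. Let $p_k=\Prob[X_m=x_{m,k}]$ and $F_k=\Prob[X\in D\mid X_m=x_{m,k}]$. Since $D$ is down-closed, $F_k\leq F_1$ for all $k$.

By induction, the terms with $j<m$ sum to at least $-\sum_kp_kF_k\ln F_k\geq-F\ln F_1$. The term with $j=m$ equals $F_1-F$, which is at least $F\ln(F_1/F)$. Adding the two bounds gives $-F\ln F$.
\end{proof}

\subsection{Uncrossing}

Given weights $c_{j,k}\geq0$, define for $f:\Omega\to\mathbb{R}$
\[
\Lambda(f)=\E[f(X)]-\sum_j\sum_{k\geq2}c_{j,k}\cdot\E\Big[\big(f(x_{j,k},X_{-j})-f(x_{j,k-1},X_{-j})\big)_+\Big].
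\]
The map $(y,z)\mapsto(y-z)_+$ is submodular. Hence $\Lambda$ is supermodular:
\begin{equation}
\label{eq:super}
\Lambda(f\vee g)+\Lambda(f\wedge g)\geq\Lambda(f)+\Lambda(g).
\end{equation}

\begin{fact}
\label{fact:uncross}
Among all functions $f\leq S$ on $\Omega$, the functional $\Lambda$ is maximized by one that is non-negative and non-decreasing.
\end{fact}

\begin{proof}
Replacing $f$ by $f\vee0$ does not lower $\Lambda$. So we may maximize over the compact set $\{0\leq f\leq S\}$. Among the maximizers, choose $f$ with the largest $\E[f(X)]$. If $g$ is another maximizer, then so is $f\vee g$ by \eqref{eq:super}. The choice of $f$ then forces $g\leq f$.

Fix a coordinate $j$. Let $p_k=\Prob[X_j=x_{j,k}]$, and let $f_k=f(x_{j,k},\cdot)$ be the $k$-th section of $f$. Then
\begin{equation}
\label{eq:sections}
\Lambda(f)=\sum_kp_k\Lambda_{-j}(f_k)-\sum_{k\geq2}c_{j,k}\,\E\big[(f_k-f_{k-1})_+\big],
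\end{equation}
where $\Lambda_{-j}$ is the same functional on the remaining coordinates. It is supermodular as well.

For each index $r$, define a function $f^r$ by its sections:
\[
f^r_k=f_k\vee f_r\quad\text{for }k\geq r,\qquad\qquad f^r_k=f_k\wedge f_r\quad\text{for }k\leq r .
\]
Since $S$ is non-decreasing, $0\leq f^r\leq S$. Also $(f_k^r-f_{k-1}^r)_+\leq(f_k-f_{k-1})_+$ for every $k$, so the second sum in \eqref{eq:sections} does not grow.

For the first sum, take $k>r$. Then $f_k^r=f_k\vee f_r$ and $f_r^k=f_k\wedge f_r$, so supermodularity gives
\[
\Lambda_{-j}(f_k^r)+\Lambda_{-j}(f_r^k)\geq\Lambda_{-j}(f_k)+\Lambda_{-j}(f_r).
\]
Summing with weights $p_kp_r$, and using $f_r^r=f_r$, we obtain $\sum_rp_r\Lambda(f^r)\geq\Lambda(f)$.

All $p_r$ are positive, so every $f^r$ is a maximizer. Hence $f^r\leq f$, which means that $f_r\leq f_k$ whenever $r\leq k$. So $f$ is non-decreasing in coordinate $j$, and $j$ was arbitrary.
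\end{proof}

\subsection{Completing the Proof}

By the assumed shape of $w$, for all $y\leq z$,
\begin{equation}
\label{eq:steps}
\big(w(z,X_{-j})-w(y,X_{-j})\big)_+\leq w(z\vee\beta_j,X_{-j})-w(y\vee\beta_j,X_{-j}).
\end{equation}
The right side telescopes along the support of $X_j$.

\medskip\noindent
{\bf Part 1 for finite supports.}
Take $c_{j,k}=\Prob[X_j\geq x_{j,k}]$. By \eqref{eq:steps},
\[
\E[w(X)]-\sum_j\E[\Delta_j(0,X_j)]\leq\Lambda(w).
\]
By Fact~\ref{fact:uncross}, $\Lambda(w)\leq\Lambda(f)$ for some non-decreasing $f$ with $0\leq f\leq S$. Let $D_z=\{f\leq z\}$, which is down-closed, and let $F_z=\Prob[X\in D_z]$. By Fact~\ref{fact:iso},
\begin{align*}
\Lambda(f)&=\E[f(X)]-\sum_j\E\big[f(X)-f(X^{(j)})\big]\\
&=\int_0^\infty\Big(1-F_z-\sum_j\Prob\big[X\notin D_z,\ X^{(j)}\in D_z\big]\Big)\dd z\\
&\leq\int_0^\infty\big(1-F_z+F_z\ln F_z\big)\dd z\;=\;J(f(X))\;\leq\;J(S(X)).
\end{align*}

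\noindent
{\bf Part 2 for finite supports.}
Take $c_{j,k}=\Prob[X_j'<x_{j,k}\leq X_j]$. By \eqref{eq:steps},
\[
\E[w(X)]-\sum_j\E[\Delta_j(X_j',X_j)]\leq\Lambda(w).
\]
Again $\Lambda(w)\leq\Lambda(f)$ for some non-decreasing $f\leq S$, and for such an $f$,
\[
\Lambda(f)=\E[f(X)]-\sum_j\E\big[(f(X)-f(X_j',X_{-j}))_+\big].
\]
Change $X$ into $X'$ one coordinate at a time. The $j$-th pair of consecutive vectors has the same law as the pair $X$, $(X_j',X_{-j})$. So the last sum is at least $\E[(f(X)-f(X'))_+]$. Therefore
\[
\Lambda(f)\leq\E[f(X)\wedge f(X')]\leq\E[S(X)\wedge S(X')].
\]

\noindent
{\bf General supports.}
Replace each $X_j$ by $\min\{\lfloor NX_j\rfloor/N,\,N\}$, and do the same for $X_j'$. The rounded values are independent and have finite supports. Rounding can only lower $S$, so it can only lower the last term in each part of the lemma. The other terms converge as $N\to\infty$, because $w$ is bounded and continuous. This proves Lemma~\ref{lem:structure}.\qed

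\end{document}
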